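\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\sumtwo}{\operatorname*{\sum\sum}}
\newcommand{\sumthree}{\operatorname*{\sum\sum\sum}}
\newcommand{\avl}{\frac1{|\LL|}\sum_{\ell\in\LL}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

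\begin{document}
\title{Trilinear forms with Kloosterman fractions\\ beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate $\sum_{a\le A}\sum_{m,n\asymp N}\alpha_m\beta_n\nu_a\e(a\overline m/n)$ for arbitrary coefficients, saving the full factor $A^{1/2}$ together with a power of $N$ whenever $A\le N^{2-\eps}$. This is the entire range in which the large sieve bound admits a power saving. As consequences we obtain a mean square estimate for determinant equations and, for dense sets of $m$ and $n$, the equidistribution of $\overline m/n$ in almost all intervals of length $N^{-2+\eps}$.
\end{abstract}

\section{Introduction}
Write $\e(x):=e^{2\pi ix}$, and in a fraction $\overline m/n$ let $\overline m$ be the inverse of $m$ modulo $n$. We are concerned with the trilinear form
\[
\B(M,N,A):=\sumthree_{\substack{1\le |a|\le A,\ m\in\M,\ n\in\Nb\\(m,n)=1}}\alpha_m\beta_n\nu_a\e\Big(\vartheta\frac{a\overline m}{n}\Big),
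\]
where $\M:=[M/2,M]$, $\Nb:=[N/2,N]$, $\vartheta$ is a non-zero integer, and nothing is assumed about the complex coefficients. Such forms govern, for example, the mean square of the zeta-function times a long Dirichlet polynomial~\cite{BCR}. In terms of the $\ell^2$-norms of the coefficients, the trivial bound is $\|\alpha\|\|\beta\|\|\nu\|(AMN)^{1/2}$.

For a single numerator and $M=N$, Duke, Friedlander and Iwaniec~\cite{DFI} saved $N^{1/48}$ by the amplification method. Bettin and Chandee~\cite[Theorem~1]{BC} sharpened their argument and brought in the sum over $a$. For $|\vartheta|A\le MN$ they proved
\[
\B(M,N,A)\ll\|\alpha\|\|\beta\|\|\nu\|\Big((AMN)^{\frac7{20}+\eps}(M+N)^{\frac14}+(AMN)^{\frac38+\eps}(AM+AN)^{\frac18}\Big).
\]
Two recent papers improve on this by spectral methods when $A$ is small. Take $M=N$ and $\vartheta=1$, and omit the factor $\|\alpha\|\|\beta\|\|\nu\|N^\eps$. Dong, Robles and Zeindler~\cite{DRZ} obtain $N^{15/16}A^{3/8}$ for $A\le N^{1/10}$, and Pascadi~\cite{Pas} obtains
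\begin{equation}\label{pas}
N^{\frac{11}{12}}A^{\frac16}\quad\text{for }A\ll N^{\frac1{14}},\qquad\quad
N^{\frac{261}{286}}A^{\frac{32}{143}}\quad\text{for }N^{\frac1{14}}\ll A\ll N^{\frac1{10}}.
\end{equation}

All these estimates deteriorate as $A$ grows. The classical large sieve, in contrast, gives
\begin{equation}\label{ls0}
\B(N,N,A)\ll\|\alpha\|\|\beta\|\|\nu\|\big(N+A^{\frac12}\big)\qquad(\vartheta=1),
\end{equation}
which saves all of $A^{1/2}$ for $A\le N^2$, but nothing more. Each of the expressions above exceeds $N$ once $A>N^{1/2}$, and we know of no earlier improvement of~\eqref{ls0} in that range. For $A\ge N^2$ none is possible, as one sees by taking $\alpha$ and $\beta$ supported at single points $m$, $n$ and $\nu_a=\e(-a\overline m/n)$. We show that~\eqref{ls0} can be improved by a power of $N$ for all $A\le N^{2-\eps}$.

Let $\theta\in[0,\frac14]$ be such that, for every congruence subgroup $\Gamma'$ of $\mathrm{PSL}_2(\Z)$, the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\Gamma'\backslash\HH)$ lies in $[\frac14-\theta^2,\infty)$. Kim and Sarnak~\cite[Appendix~2]{Kim} showed that one can take $\theta=\frac7{64}$, and Selberg conjectured that one can take $\theta=0$.

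\begin{theorem}\label{main}
Let $|\vartheta|A\le MN$. Then
\begin{equation}\label{mainb}
\B(M,N,A)\ll\|\alpha\|\|\beta\|\|\nu\|(M+N)^{1+\eps}\bigg((M+N)^{-\eta}+\Big(\frac{|\vartheta|A}{MN}\Big)^{\kappa}\bigg),
\end{equation}
where
\[
\eta:=\frac{1-2\theta}{12-16\theta},\qquad \kappa:=\frac{1-2\theta}{20-24\theta}.
\]
In particular, \eqref{mainb} holds unconditionally with $\eta=\frac{25}{328}$ and $\kappa=\frac{25}{556}$.
\end{theorem}

In the normalization of~\eqref{pas}, the unconditional bound is
\[
N^{\frac{303}{328}}\quad\text{for }A\le N^{\frac{25}{82}},\qquad\quad
N(A/N^2)^{\frac{25}{556}}\quad\text{for }N^{\frac{25}{82}}\le A\le N^2.
\]
It is stronger than all the estimates quoted above throughout $N^{7/164+\eps}\le A\le N^{2-\eps}$; note that $\frac7{164}=0.042\ldots$\,. Under Selberg's conjecture it becomes $N^{11/12}+A^{1/20}N^{9/10}$.

\begin{remark}
In the same normalization one would hope for $(N+A)^{1/2}$ (compare the conjecture in~\cite{BCR}), and we fall well short of this. For $A<N^{7/164}$, and thus for bilinear forms, Pascadi's bound~\eqref{pas} remains the better one. Also, we treat $\vartheta a$ as a single variable, so the bound of~\cite{BC} can be better when $|\vartheta|$ is large and $A$ is small.
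\end{remark}

We record two consequences, which correspond to the two applications given in~\cite{BC}. In both of them the large sieve yields the stated bound without its last factor.

\begin{corol}\label{c1}
Fix smooth functions $f,g$ supported in $[\frac12,1]$. For $\alpha,\beta$ supported on $\Nb$, put
\begin{align*}
E(\Delta):={}&\sum_{m_1n_2-m_2n_1=\Delta}f\Big(\frac{m_1}N\Big)g\Big(\frac{m_2}N\Big)\alpha_{n_1}\beta_{n_2}\\
&-\sum_{(n_1,n_2)\mid\Delta}\frac{(n_1,n_2)}{n_1n_2}\alpha_{n_1}\beta_{n_2}\int_\R f\Big(\frac{x+\Delta}{Nn_2}\Big)g\Big(\frac{x}{Nn_1}\Big)\,dx.
\end{align*}
Then, for $1\le A\le N^2$,
\[
\sum_{1\le|\Delta|\le A}|E(\Delta)|^2\ll\|\alpha\|^2\|\beta\|^2N^{2+\eps}\big(N^{-2\eta}+(A/N^2)^{2\kappa}\big).
\]
\end{corol}

\begin{corol}\label{c2}
Let $\U,\V\subseteq\Nb$ be any sets of integers. Let $P$ be the number of coprime pairs $(m,n)\in\U\times\V$, and let $P(x,\delta)$ count those with $\overline m/n\in[x,x+\delta)$ modulo $1$. Then, for $N^{-2}\le\delta\le1$,
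\[
\int_0^1|P(x,\delta)-\delta P|^2\,dx\ll\delta^2|\U||\V|N^{2+\eps}\big(N^{-2\eta}+(\delta N^2)^{-2\kappa}\big).
\]
\end{corol}

If $P\gg N^2$, it follows that almost every interval of length $N^{-2+\eps}$ contains asymptotically the expected number of fractions. The exponent $-2$ is best possible, since there are only $O(N^2)$ fractions in all.

Our proof also applies to the form
\[
\mathscr A(M,N,A):=\sumthree_{\substack{1\le |a|\le A,\ m\in\M,\ n\in\Nb\\(m,n)=(2,mn)=1}}\alpha_m\beta_n\nu_a\Big(\frac mn\Big)\e\Big(\vartheta\frac{a\overline m}{n}\Big),
\]
twisted by the Jacobi symbol. Here the result improves on~\cite[Theorem~2]{BC} even for a single fixed numerator: when $M=N$ the saving rises from $N^{1/20}$ to $N^{25/328}$.

\begin{theorem}\label{twist}
Let $|\vartheta|A\le MN$. Then $\mathscr A(M,N,A)$ satisfies the bound~\eqref{mainb}.
\end{theorem}

\section{Outline of the proof of Theorem~\ref{main}}\label{out}
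The amplifier and the passage to the complementary divisor come from~\cite{DFI}, and the efficient second use of the Cauchy--Schwarz inequality comes from~\cite{BC} and~\cite{Pas}. Spectral theory was applied to this problem in~\cite{DRZ} and~\cite{Pas}, and a footnote in~\cite{Pas} raises the possibility of saving up to $A^{1/2}$ by means of a second spectral large sieve. We proceed differently, in that we never open the sum over $a$. We regard it as an arbitrary function of $\overline m/n$ which varies on the scale $1/A$, and no Kloosterman sums appear.

Since $\nu$ is arbitrary, we may replace $A$ by $|\vartheta|\lfloor A\rfloor$ and take $\vartheta=1$. We may also suppose $M\ge N$. Indeed, the reciprocity law
\begin{equation}\label{rec}
\frac{\overline m}n\equiv-\frac{\overline n}m+\frac1{mn}\md1
\end{equation}
exchanges $m$ and $n$, and the Taylor series of $\e(a/mn)$ separates the variables at bounded cost because $|a|/mn\le4$. Fix $\alpha,\beta$ with $\|\alpha\|,\|\beta\|\le1$, and for a function $\Phi$ on $\R/\Z$ put
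\[
\B(\Phi):=\sumtwo_{\substack{m\in\M,\ n\in\Nb\\(m,n)=1}}\alpha_m\beta_n\Phi\Big(\frac{\overline m}n\Big),\qquad\quad R:=\frac{MN}A\ge1.
\]
Our goal is to prove, with $1\le L\le R^{1/10}$ as large as possible, that
\begin{equation}\label{goal}
\B(\Phi)\ll M^{1+\eps}L^{-\frac12}\|\Phi\|_2\qquad\text{for }\Phi(x)=\sum_{1\le|a|\le A}\nu_a\e(ax).
\end{equation}
For any trigonometric polynomial $\Phi$ of degree at most $A$, the large sieve~\cite[Theorem~7.11]{IK} gives
\begin{equation}\label{ls}
\sumtwo_{\substack{m\in\M,\ n\in\Nb\\(m,n)=1}}\Big|\Phi\Big(\frac{\overline m}n\Big)\Big|^2\ll\frac MN(N^2+A)\|\Phi\|_2^2=\Big(MN+\frac{M^2}R\Big)\|\Phi\|_2^2.
\end{equation}
This settles~\eqref{goal} unless
\begin{equation}\label{ass}
M^{\eps_0}\le L\le R^{\frac1{10}},\qquad N\ge M/L,
\end{equation}
where $\eps_0>0$ is fixed and arbitrarily small and $M$ is large in terms of $\eps_0$. We assume this from now on.

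Let $\LL$ be the set of primes $\ell\equiv1\md4$ in $(L,2L]$, so that $|\LL|\gg L/\log L$. We call a trigonometric polynomial $\Phi$ \emph{$\ell$-balanced} if, for every real $x$,
\[
\sum_{j\md\ell}\Phi\Big(x+\frac j\ell\Big)=0\qquad\text{and}\qquad\sum_{j\md\ell}\Big|\Phi\Big(x+\frac j\ell\Big)\Big|^2\le\ell.
\]
Such a polynomial has $\|\Phi\|_2\le1$ and $\|\Phi\|_\infty^2\le\ell$. We first treat averages of balanced polynomials.

\begin{prop}\label{pbal}
Assume~\eqref{ass}, and let $Y\ge1$ satisfy $L^6Y\le R$ and $L^8Y\le M^2$. For each $\ell\in\LL$ let $\Phi_\ell$ be $\ell$-balanced and of degree at most $A$. Then
\[
\avl\B(\Phi_\ell)\ll M^{1+\eps}\big(L^{-\frac12}+Y^{-\frac{1-2\theta}8}\big).
\]
\end{prop}

By~\eqref{ls}, the terms with $\ell\mid mn$ contribute to the left-hand side
\[
\ll M\avl\Big(\sum_{\ell\mid m}|\alpha_m|^2+\sum_{\ell\mid n}|\beta_n|^2\Big)^{\frac12}\ll M^{1+\eps}L^{-\frac12}.
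\]
Let $\B^*$ be the contribution of the other terms. As in~\cite{Pas}, we amplify by sorting into residue classes rather than by characters. Fix a smooth $w\ge0$, supported in $[\frac14,2]$ and equal to $1$ on $[\frac12,1]$. Grouping the pairs $(\ell,n)$ by the class of $n\overline\ell$ modulo $m$ and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{amp}
|\B^*|^2\le\frac M{|\LL|^2}\sum_mw\Big(\frac mM\Big)\sum_{r\md m}\bigg|\sumtwo_{\substack{\ell\in\LL,\ n\equiv r\ell\md m\\ \ell\nmid mn,\ (m,n)=1}}\beta_n\Phi_\ell\Big(\frac{\overline m}n\Big)\bigg|^2=\frac M{|\LL|^2}(\mathscr D+\mathscr O).
\end{equation}
Here $\mathscr D$ and $\mathscr O$ collect the terms with $\ell_1=\ell_2$ and with $\ell_1\ne\ell_2$ when the square is expanded. The remaining steps are as follows.
\begin{itemize}
\item In Section~\ref{sdiag} we bound $\mathscr D$, after discarding a few moduli $n$.
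\item In Section~\ref{soff} we bound $\mathscr O$ by a mean square over the modular group. The latter is estimated in the appendix, using only the spectral gap and lattice point counting. Section~\ref{sopt} concludes the proof of Proposition~\ref{pbal} and fixes $L$.
\item In Section~\ref{slarge} we treat polynomials concentrated on a small set, for which no cancellation is needed.
\item In Section~\ref{scomp} we decompose an arbitrary $\Phi$ into polynomials of these two kinds.
\end{itemize}
Theorem~\ref{twist} and the corollaries are proved in Sections~\ref{stw} and~\ref{scor}.

\begin{rem*}
The value of $\eps>0$ is arbitrarily small and need not be the same at each occurrence. Implied constants may depend on $\eps$ and $\eps_0$.
\end{rem*}

\section{The diagonal terms}\label{sdiag}
When $A>N$, a polynomial of degree $A$ can be large at all fractions with a given denominator. The following lemma shows that this happens for few denominators. For a function $G$ on $\R/\Z$, let $G^*(n)$ be the sum of $G(r/n)$ over the reduced residues $r$ modulo $n$.

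\begin{lemma}\label{var}
If $G$ is a trigonometric polynomial of degree at most $2A$ and $Q\ge1$, then
\[
\sum_{n\le Q}\big|G^*(n)-\varphi(n)\widehat G(0)\big|^2\ll(AQ)^{1+\eps}\|G\|_2^2.
\]
\end{lemma}
\begin{proof}
The difference equals $\sum_{a\ne0}\widehat G(a)c_n(a)$, where the Ramanujan sum satisfies $|c_n(a)|\le(a,n)$. Now apply the Cauchy--Schwarz inequality, with the bounds $\sum_{1\le|a|\le2A}(a,n)\le4A\tau(n)$ and $\sum_{n\le Q}(a,n)\le Q\tau(|a|)$.
\end{proof}

Take $G:=|\LL|^{-1}\sum_\ell|\Phi_\ell|^2$. Then $0\le G\le2L$ and $\widehat G(0)\le1$, so $\|G\|_2^2\le2L$. If $n\le N$ and $G^*(n)>2N$, the difference in Lemma~\ref{var} exceeds both $N$ and $G^*(n)/2$. Hence the sum of $G^*(n)$ over such $n$ is $O(M^\eps AL)$, and these $n$ contribute to $\B^*$ at most
\[
\sumtwo_{\substack{(m,n)=1\\G^*(n)>2N}}|\alpha_m\beta_n|\,G\Big(\frac{\overline m}n\Big)^{\frac12}\ll M^\eps\Big(\frac MNAL\Big)^{\frac12}=M^{1+\eps}\Big(\frac LR\Big)^{\frac12}\le M^{1+\eps}L^{-\frac12}.
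\]
We remove them before applying~\eqref{amp}, and so we may assume that $G^*(n)\le2N$ on the support of $\beta$.

In $\mathscr D$ we have $n_1\equiv n_2\md m$ with $m\ge N/4$, so each of $n_1,n_2$ determines the other up to $O(1)$ choices. Therefore
\begin{equation}\label{diag}
\mathscr D\ll|\LL|\sum_n|\beta_n|^2\sum_{\substack{m\le2M\\(m,n)=1}}G\Big(\frac{\overline m}n\Big)\ll|\LL|\frac MN\sum_n|\beta_n|^2G^*(n)\ll LM.
\end{equation}

\section{The off-diagonal terms}\label{soff}
We now turn to
\[
\mathscr O=\sum_{\substack{\ell_1,\ell_2\in\LL\\\ell_1\ne\ell_2}}\ \sumthree_{\substack{m,n_1,n_2:\ \ell_2n_1\equiv\ell_1n_2\md m\\(m,\ell_1\ell_2n_1n_2)=1,\ \ell_1\nmid n_1,\ \ell_2\nmid n_2}}w\Big(\frac mM\Big)\beta_{n_1}\overline{\beta_{n_2}}\,\Phi_{\ell_1}\Big(\frac{\overline m}{n_1}\Big)\overline{\Phi_{\ell_2}\Big(\frac{\overline m}{n_2}\Big)}.
\]

\subsection{Passing to the modular group}\label{smod}
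Write $n_1=gh_1$ and $n_2=gh_2$ with $(h_1,h_2)=1$. As $(g,m)=1$, the congruence says that
\[
k:=\ell_2h_1-\ell_1h_2=dm
\]
for an integer $d$. The conditions $\ell_1\nmid n_1$ and $\ell_2\nmid n_2$ give $(gk,\ell_1\ell_2)=1$. In particular $d\ne0$, and $|d|\le8LN/(gM)$ by the support of $w$. Thus $g\le8L$, and $t:=(\ell_1,\ell_2,d)$ belongs to
\begin{equation}\label{defT}
\T_g:=\big\{(\ell_1,\ell_2,d)\in\LL^2\times\Z:\ \ell_1\ne\ell_2,\ 1\le|d|\le8L/g,\ (gd,\ell_1\ell_2)=1\big\}.
\end{equation}
Conversely, suppose that $t\in\T_g$ and that $m=k/d$ is an integer coprime to $g\ell_1\ell_2$. Then $(k,\ell_1\ell_2)=1$, whence $\ell_j\nmid h_j$ and $(k,h_j)=(\ell_j,h_j)=1$ for $j=1,2$. So all the conditions of summation in $\mathscr O$ hold.

Complete $(h_1,h_2)$ to a matrix and set
\[
\gamma=\begin{pmatrix}b_1&b_2\\h_1&h_2\end{pmatrix}\in\mathrm{SL}_2(\Z),\qquad v_t:=\begin{pmatrix}\ell_2\\-\ell_1\end{pmatrix},\qquad\gamma v_t=\begin{pmatrix}u\\k\end{pmatrix},\qquad x_j:=\frac{b_j}{h_j}.
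\]
From $\det\gamma=1$ we get $uh_j-b_jdm=\ell_j$ for $j=1,2$. Multiplying by the inverse of $m$ modulo $g\ell_jh_j$ and dividing by this modulus, we find
\[
\frac{\overline m}{n_j}\equiv\frac{u\overline m-dx_j}{g\ell_j}\md1.
\]
For an integer vector $v$ with entries $u,k$ and real $x_1,x_2$, we accordingly define
\begin{equation}\label{defPsi}
\Psi_t(x_1,x_2,v):=\Phi_{\ell_1}\Big(\frac{u\overline m-dx_1}{g\ell_1}\Big)\overline{\Phi_{\ell_2}\Big(\frac{u\overline m-dx_2}{g\ell_2}\Big)}
\end{equation}
if $m:=k/d$ is an integer coprime to $g\ell_1\ell_2$, and $\Psi_t(x_1,x_2,v):=0$ otherwise. This function is unchanged by the substitution
\begin{equation}\label{per}
(x_1,x_2,u,k)\mapsto(x_1+1,x_2+1,u+k,k).
\end{equation}
We have shown that
\[
\mathscr O=\sum_{g\le8L}\ \sumtwo_{(h_1,h_2)=1}\beta_{gh_1}\overline{\beta_{gh_2}}\sum_{t\in\T_g}w\Big(\frac{\ell_2h_1-\ell_1h_2}{dM}\Big)\Psi_t(x_1,x_2,\gamma v_t).
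\]

\subsection{Separating the variables}
Split the sum according to the sign of $d$ and into dyadic ranges $D\le|d|<2D$. We need only consider those with $\delta:=DgM/(LN)\le8$. Put
\[
\xi_1:=\log\frac{\ell_2h_1}{\ell_1h_2},\qquad\xi_2:=\log\frac{\delta\ell_1h_2}{|d|M}.
\]
Both numbers lie in $[-2,2]$. So, for a fixed $\omega\in C_c^\infty(\R)$ equal to $1$ on this interval, the weight is
\[
\omega(\xi_1)\omega(\xi_2)\,w\big(\pm e^{\xi_2}(e^{\xi_1}-1)/\delta\big).
\]
As a function of $(\xi_1/\delta,\xi_2)$, this has bounded support and bounded derivatives of each order, uniformly in $\delta$. Its Fourier transform therefore has $L^1$-norm $O(1)$. Moreover, $\e(\lambda_1\xi_1+\lambda_2\xi_2)$ is the product of a unimodular function of $(h_1,h_2)$ and a unimodular function of $t$. By Fourier inversion, the Cauchy--Schwarz inequality in $h_1,h_2$ and the bound $\sum_{g,h}|\beta_{gh}|^2\ll M^\eps$, we obtain
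\begin{equation}\label{cs2}
|\mathscr O|^2\ll M^\eps\sup_{g,\,c}\Sigma,\qquad\Sigma:=\sumtwo_{\substack{gh_1,gh_2\in\Nb\\(h_1,h_2)=1}}\Big|\sum_{t\in\T_g}c_t\Psi_t(x_1,x_2,\gamma v_t)\Big|^2,
\end{equation}
where the supremum is over $g\le8L$ and all coefficients with $|c_t|\le1$.

\subsection{Bounding the mean square}
Put $H:=M^2/(g^2L^6Y)$. The hypotheses of Proposition~\ref{pbal} give
\begin{equation}\label{Hb}
\max(A,L^2)\le g^2H\le N^2.
\end{equation}
The point $\gamma i$ of the upper half-plane has imaginary part $(h_1^2+h_2^2)^{-1}\asymp g^2/N^2$. Its real part lies between $x_2$ and $x_1=x_2+1/(h_1h_2)$. Consider the box
\[
\mathcal R_\gamma:=\{z=x+iy:\ |x-\operatorname{Re}\gamma i|\le1/H,\ 1/H\le y<2/H\},
\]
which has area $1$ for the measure $d\mu=y^{-2}dx\,dy$. Writing $\rho$ for the hyperbolic distance, we deduce from~\eqref{Hb} that every $z\in\mathcal R_\gamma$ satisfies
\begin{equation}\label{box}
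x-x_1,\ x-x_2\ll\frac1H,\qquad\cosh\rho(z,\gamma i)\ll\frac{N^2}{g^2H}\le L^6Y.
\end{equation}

Next we replace $x_1$ and $x_2$ by $x$. The polynomials $(2\pi A)^{-r}\Phi_\ell^{(r)}$ are again $\ell$-balanced, by Bernstein's inequality applied to $\sum_j\lambda_j\Phi_\ell(x+j/\ell)$ for every unit vector $(\lambda_j)$. Also $A|d|/(g\ell)\le8A/g^2\le8H$. We expand both factors of~\eqref{defPsi} in Taylor series about $x$, and absorb the powers of $Ad/(8g\ell_jH)$ into $c_t$. With an absolute constant $C$, this gives
\[
\Big|\sum_{t\in\T_g}c_t\Psi_t(x_1,x_2,\gamma v_t)\Big|^2\ll\sum_{r_1,r_2\ge0}\frac{C^{r_1+r_2}}{r_1!\,r_2!}|F_{r_1,r_2}(x,\gamma)|^2\qquad(z\in\mathcal R_\gamma),
\]
where each $F_{r_1,r_2}$ is a sum of the type~\eqref{defF} in the appendix, with $\iota=0$.

Integrate over $\mathcal R_\gamma$ and sum over $h_1,h_2$. By~\eqref{per}, we may fold the $x$-integral onto $[0,1)$ if we let $\gamma$ run over all matrices with the given bottom row. In view of~\eqref{Hb} and~\eqref{box}, Lemma~\ref{key} applies with $Y$ replaced by a constant multiple of itself, and yields
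\[
\Sigma\ll M^\eps HL^6Y\big(L^2+gL^4Y^{\theta-\frac12}\big)\le M^{2+\eps}\big(L^2+L^4Y^{\theta-\frac12}\big).
\]
Thus, by~\eqref{cs2},
\begin{equation}\label{off}
\mathscr O\ll M^{1+\eps}\big(L+L^2Y^{-\frac{1-2\theta}4}\big).
\end{equation}

\section{Choosing the parameters $Y$ and $L$}\label{sopt}
Inserting~\eqref{diag} and~\eqref{off} in~\eqref{amp}, we get $|\B^*|^2\ll M^{2+\eps}(L^{-1}+Y^{-(1-2\theta)/4})$, which proves Proposition~\ref{pbal}. The two terms are equal when $Y=L^{4/(1-2\theta)}$. For this value we have $L^6Y=L^{1/(2\kappa)}$ and $L^8Y=L^{1/\eta}$, so the largest admissible choice is
\begin{equation}\label{Lch}
L:=\min(M^{2\eta},R^{2\kappa}).
\end{equation}
It satisfies $L\le R^{1/10}$, because $\kappa\le\frac1{20}$. With this $L$, and under~\eqref{ass}, we conclude that
\begin{equation}\label{bal}
\avl\B(\Phi_\ell)\ll M^{1+\eps}L^{-\frac12}
\end{equation}
for all $\ell$-balanced polynomials $\Phi_\ell$ of degree at most $A$.

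\section{The contribution of the large values}\label{slarge}
\begin{prop}\label{psp}
Assume~\eqref{ass}. If $\Phi$ has degree at most $A$ and $\|\Phi\|_2\le1$, then
\[
\sumtwo_{(m,n)=1}\Big|\alpha_m\beta_n\Phi\Big(\frac{\overline m}n\Big)\Big|\ll M^{1+\eps}\big(\|\Phi\|_1+L^{-\frac12}\big).
\]
\end{prop}

We begin the proof by constructing a majorant. Let $\mathcal F_A$ be the Fej\'er kernel of order $A$, and let $E(x):=A(1+A\|x\|)^{-2}$, with $\|x\|$ the distance from $x$ to $\Z$. Since $\Phi=\Phi*(2\mathcal F_{2A}-\mathcal F_A)$, we have $|\Phi|\ll|\Phi|*E$. The function $E$ changes by a bounded factor under shifts of size $O(1/A)$, and $\mathcal F_A$ has mass $\gg1$ on $\|x\|\le1/A$. Hence $G:=|\Phi|*E*\mathcal F_A$ is a non-negative polynomial of degree at most $A$ with
\[
|\Phi|\ll G,\qquad\|G\|_1\ll\|\Phi\|_1,\qquad\|G\|_2\ll1,\qquad G(x)\asymp G(x')\ \text{ if }\|x-x'\|\le4/A.
\]
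In particular $G(\overline m/n)\asymp G(-\overline n/m)$ by~\eqref{rec}, so we are free to exchange the two variables, replacing $G(x)$ by $G(-x)$.

Coefficients of modulus less than $1/M$ contribute $O(M^{1/2})$ by~\eqref{ls}, and we split the others into dyadic level sets. It thus suffices to prove
\begin{equation}\label{J}
J:=\sumtwo_{\substack{m\in\U,\ n\in\V\\(m,n)=1}}G\Big(\frac{\overline m}n\Big)\ll M^{1+\eps}(UV)^{\frac12}\big(\|\Phi\|_1+L^{-\frac12}\big)
\end{equation}
for sets of integers $\U\subseteq[1,M]$ and $\V\subseteq[Q/2,Q]$, where $Q\in\{M,N\}$ and $V:=|\V|\le U:=|\U|$.

\subsection{The case $U\ge ML/R$}
Each class modulo $n$ contains $O(M/Q)$ elements of $\U$. By Lemma~\ref{var},
\[
J\ll\frac MQ\sum_{n\in\V}G^*(n)\ll MV\|\Phi\|_1+M^{1+\eps}\Big(\frac{VA}Q\Big)^{\frac12}.
\]
Since $A/Q\le M/R\le U/L$, this gives~\eqref{J}.

\subsection{The case $U<ML/R$}
Put $Z:=Q^2/A$. From~\eqref{ass} we have
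\begin{equation}\label{ZV}
Z\ge RN/M\ge L^9,\qquad V\le ML^{-9}.
\end{equation}
Cut $\R/\Z$ into $A$ equal arcs and apply the Cauchy--Schwarz inequality over the arcs. This shows that $J^2$ is $O(A)$ times the number of quadruples $m,m'\in\U$, $n,n'\in\V$ with $(m,n)=(m',n')=1$ and
\[
\frac{\overline m}n-\frac{\overline{m'}}{n'}\equiv\frac q{nn'}\md1\qquad\text{for some integer }|q|\le Z.
\]
This relation implies $n'\equiv qm\md n$, and it determines $m'$ modulo $n'$ in terms of the other variables. So $J^2\ll AMQ^{-1}\mathcal Z$, where $\mathcal Z$ counts the solutions of
\[
n'\equiv qm\md n,\qquad n,n'\in\V,\quad m\in\U,\quad(m,n)=1,\quad|q|\le Z.
\]
To obtain~\eqref{J} it is now enough to show that
\begin{equation}\label{Zb}
\mathcal Z\ll M^\eps UV\frac{MZ}{QL}.
\end{equation}
There are $O(UV)$ solutions with $q=0$. For the others we put $f=(q,n)$, note that $f\mid n'$, divide the congruence by $f$, and detect it by characters. They number at most
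\begin{equation}\label{chars}
\sum_{n\in\V}\sum_{fn_0=n}\frac2{\varphi(n_0)}\sum_{\chi\md{n_0}}\Big|\sum_{m\in\U}\chi(m)\Big|\Big|\sum_{fn_0'\in\V}\chi(n_0')\Big|\Big|\sum_{1\le q\le Z/f}\chi(q)\Big|.
\end{equation}

For a primitive character $\psi$, let $S(\psi):=\max_{y\le Z}|\sum_{1\le q\le y}\psi(q)q^{-1/2}|$, and call $\psi$ \emph{large} if $S(\psi)>Z^{1/2}/L$. Detecting the condition $q\le y$ by additive characters gives
\[
S(\psi)\ll\int_0^1\Big|\sum_{1\le q\le Z}\psi(q)q^{-\frac12}\e(q\xi)\Big|\min(Z,\|\xi\|^{-1})\,d\xi.
\]
By H\"older's inequality and the multiplicative large sieve~\cite[Theorem~7.13]{IK}, the sum of $S(\psi)^{2j}$ over all $\psi$ of conductor at most $C$ is $O_j(M^\eps(C^2+Z^j))$. For $2\le C\le2M$ we take $j=\lceil2\log C/\log Z\rceil$, which is bounded in terms of $\eps_0$. Using~\eqref{ZV}, we see that the number of large characters of conductor at most $C$ is
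\begin{equation}\label{nl}
\ll M^\eps L^{2j}\le M^\eps L^2C^{\frac49}.
\end{equation}

Suppose that $\chi$ is induced by a character which is not large. By M\"obius inversion and partial summation, the sum over $q$ in~\eqref{chars} is then $O(M^\eps ZL^{-1}f^{-1/2})$. By the Cauchy--Schwarz inequality and orthogonality, these $\chi$ contribute
\[
\ll M^\eps\sum_{n\in\V}\sum_{f\mid n}\frac Z{Lf^{1/2}}\Big(\frac{UfM}Q\Big)^{\frac12}V^{\frac12}\ll M^\eps UV\frac{MZ}{QL},
\]
where we used $V\le U$. For the remaining $\chi$ we bound the three sums trivially. A given conductor $r$ divides at most $\min(V,M/r)\le V^{5/9}(M/r)^{4/9}$ elements of $\V$. Summing over dyadic ranges of $r$ by means of~\eqref{nl}, and using~\eqref{ZV}, we find that these $\chi$ contribute
\[
\ll M^\eps\frac{UVZ}QL^2V^{\frac59}M^{\frac49}\le M^\eps UV\frac{MZ}{QL^3}.
\]
This proves~\eqref{Zb}, and with it Proposition~\ref{psp}.

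\section{Completion of the proof of Theorem~\ref{main}}\label{scomp}
Let $L$ be given by~\eqref{Lch}. Let $\Pi$ be the orthogonal projection of $L^2(\R/\Z)$ onto the frequencies $1\le|a|\le A$; it is convolution with a kernel of $L^1$-norm $O(\log M)$. Let $\Pi_\ell$ be the average over the translations by multiples of $1/\ell$, which is the projection onto the frequencies divisible by $\ell$. Denote by $\mathfrak B$ the maximum of $|\B(\Phi)|$ over all $\Phi$ with $\Pi\Phi=\Phi$ and $\|\Phi\|_2\le1$, and let $\Phi$ attain it. We write $\Phi=\Phi^\sharp+\Phi^\flat$, where
\[
\Phi^\sharp:=\Pi\big(\Phi\mathbf 1_{|\Phi|^2>L}\big),\qquad\Phi^\flat:=\Pi\big(\Phi\mathbf 1_{|\Phi|^2\le L}\big).
\]
Then $\|\Phi^\sharp\|_2\le1$ and $\|\Phi^\sharp\|_1\ll L^{-1/2}\log M$, so Proposition~\ref{psp} gives $\B(\Phi^\sharp)\ll M^{1+\eps}L^{-1/2}$.

The other part satisfies $\|\Phi^\flat\|_2\le1$ and $\|\Phi^\flat\|_\infty\ll L^{1/2}\log M$. Put $\sigma_\ell:=\Pi_\ell|\Phi^\flat|^2$. A non-zero frequency of $|\Phi^\flat|^2$ is divisible by at most $\log2A$ primes of $\LL$. Hence, by Parseval's identity,
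\[
\avl\|\sigma_\ell\|_2^2\le W:=1+\frac{\log2A}{|\LL|}\|\Phi^\flat\|_4^4\ll\log^4M.
\]
The set $\mathcal E_\ell:=\{x:\sigma_\ell(x)>16W\}$ is invariant under translation by $1/\ell$. Therefore
\begin{equation}\label{exc}
\avl\int_{\mathcal E_\ell}|\Phi^\flat|^2=\avl\int_{\mathcal E_\ell}\sigma_\ell\le\frac1{16W}\cdot\avl\|\sigma_\ell\|_2^2\le\frac1{16}.
\end{equation}
Now define
\[
\Phi_\ell:=(1-\Pi_\ell)\Pi\big(\Phi^\flat(1-\mathbf 1_{\mathcal E_\ell})\big).
\]
The norm $f\mapsto\sup_x(\Pi_\ell|f|^2(x))^{1/2}$ is translation invariant, so $\Pi$ increases it by a factor $O(\log M)$ at most, while $1-\Pi_\ell$ does not increase it. Thus $\Phi_\ell$ is $O(\log^3M)$ times an $\ell$-balanced polynomial of degree at most $A$, and~\eqref{bal} applies. What is left is
\[
\Phi^\circ:=\Phi^\flat-\avl\Phi_\ell=\avl\Pi_\ell\Phi^\flat+\avl(1-\Pi_\ell)\Pi(\Phi^\flat\mathbf 1_{\mathcal E_\ell}),
\]
which satisfies $\Pi\Phi^\circ=\Phi^\circ$. Since $\Phi^\flat$ has no constant term, the first average has $L^2$-norm at most $(\log A)/|\LL|\le\frac14$. The second has norm at most $\frac14$ by~\eqref{exc}. It follows that $|\B(\Phi^\circ)|\le\frac12\mathfrak B$, and so
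\[
\mathfrak B\le\tfrac12\mathfrak B+O(M^{1+\eps}L^{-\frac12}).
\]
This proves~\eqref{goal} for the value~\eqref{Lch}, which is Theorem~\ref{main}.

\section{Proof of Theorem~\ref{twist}}\label{stw}
Fix the classes of $m$ and $n$ modulo $4$. By quadratic reciprocity we may again assume $M\ge N$, and we may insert the symbol in $\B(\Phi)$ in the form $(\frac nm)$. This does not affect the estimates made with absolute values, nor the argument of Section~\ref{scomp}. So only the treatment of~\eqref{amp} needs attention.

If $n\equiv r\ell\md m$, then $(\frac nm)=(\frac rm)(\frac m\ell)$, since $\ell\equiv1\md4$. The first factor disappears in the Cauchy--Schwarz inequality. The second is defined for even $m$ too, so we obtain~\eqref{amp} with $\Phi_\ell$ multiplied by $(\frac m\ell)$. This leaves $\mathscr D$ unchanged. In the notation of Section~\ref{smod}, it multiplies the terms of $\mathscr O$ by
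\[
\Big(\frac m{\ell_1\ell_2}\Big)=\Big(\frac d{\ell_1\ell_2}\Big)\Big(\frac k{\ell_1\ell_2}\Big).
\]
We absorb the first factor on the right into $c_t$ and apply Lemma~\ref{key} with $\iota=1$. Then~\eqref{off} follows as before.

\section{Proof of Corollaries~\ref{c1} and~\ref{c2}}\label{scor}
For $\alpha,\beta$ supported on $\Nb$, put $B_a:=\sum_{(m,n)=1}\alpha_m\beta_n\e(a\overline m/n)$. By duality, Theorem~\ref{main} and~\eqref{ls0} show that for every $A\ge1$
\begin{equation}\label{ms}
\sum_{1\le|a|\le A}|B_a|^2\ll\|\alpha\|^2\|\beta\|^2N^{2+\eps}\big(N^{-2\eta}+(A/N^2)^{2\kappa}+A/N^2\big).
\end{equation}

For Corollary~\ref{c1}, let $r=(n_1,n_2)$ and write $n_j=rn_j'$, $\Delta=r\Delta'$. Eliminating $m_2$ leaves the condition $m_1\equiv\Delta'\overline{n_2'}\md{n_1'}$. We apply Poisson summation in $m_1$. The zero frequency gives the main term, and therefore
\[
E(\Delta)=\sum_{r\mid\Delta}\sum_{h\ne0}\ \sumtwo_{(n_1',n_2')=1}\alpha_{n_1}\beta_{n_2}\e\Big(\frac{h\Delta'\overline{n_2'}}{n_1'}\Big)I_{r,h}\Big(\frac{n_1}N,\frac{n_2}N,\frac\Delta{N^2}\Big),
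\]
where
\[
I_{r,h}(y_1,y_2,y_3):=\frac r{y_1}\int_\R f(x)g\Big(\frac{xy_2-y_3}{y_1}\Big)\e\Big(-\frac{hrx}{y_1}\Big)\,dx.
\]
By repeated integration by parts, $I_{r,h}$ and each of its derivatives are $O(|hr|^{-10})$ on a neighbourhood of $[\frac12,1]^2\times[-1,1]$. Hence Fourier inversion separates $n_1,n_2,\Delta$ with a weight of $L^1$-norm $O(|hr|^{-10})$. For each $r$ and $h$ we apply~\eqref{ms} with $N/r$ and $|h|A/r$ in place of $N$ and $A$. Summing by Minkowski's inequality gives the corollary.

For Corollary~\ref{c2}, let $\alpha,\beta$ be the indicator functions of $\U,\V$. By Parseval's identity the integral is at most $\sum_{a\ne0}\min(\delta,|a|^{-1})^2|B_a|^2$. The result follows on applying~\eqref{ms} with $A=2^j/\delta$ for $j\ge0$.

\appendix
\section{Appendix: A mean square estimate on the modular group}
We work directly with automorphic kernels and split the radius of the kernel into parts, in the manner of Grimmelt and Merikoski~\cite{GM}. The use of a lattice point count to limit the effect of small eigenvalues is as in Sarnak and Xue~\cite{SX}. Absorbing the average over the levels by a divisor bound is an idea found in~\cite{Pas}.

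Let $\Gamma:=\mathrm{PSL}_2(\Z)$, $L\ge8$, $1\le g\le8L$ and $\iota\in\{0,1\}$. Let $\T_g$ be as in~\eqref{defT}, and let $v_t$ be as in Section~\ref{smod}. For each $\ell\in\LL$ let $\Phi_\ell$ and $\widetilde\Phi_\ell$ be $\ell$-balanced. For $t=(\ell_1,\ell_2,d)\in\T_g$ and a vector $v$ with entries $u,k$, put
\[
\Psi_t(x,v):=\Big(\frac k{\ell_1\ell_2}\Big)^{\iota}\,\Phi_{\ell_1}\Big(\frac{u\overline m-dx}{g\ell_1}\Big)\overline{\widetilde\Phi_{\ell_2}\Big(\frac{u\overline m-dx}{g\ell_2}\Big)}
\]
if $m:=k/d$ is an integer coprime to $g\ell_1\ell_2$, and $\Psi_t(x,v):=0$ otherwise. This is even in $v$. Given coefficients $|c_t|\le1$, set
\begin{equation}\label{defF}
F(x,\gamma):=\sum_{t\in\T_g}c_t\Psi_t(x,\gamma v_t)\qquad(x\in\R,\ \gamma\in\Gamma).
\end{equation}

\begin{lemma}\label{key}
Let $H\ge L^2/g^2$, $Y\ge1$ and $\mathcal S:=\{x+iy:0\le x<1,\ 1/H\le y<2/H\}$. Then, with $z=x+iy$,
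\begin{equation}\label{keyb}
\int_{\mathcal S}\sum_{\substack{\gamma\in\Gamma\\\rho(z,\gamma i)\le\log(L^6Y)}}|F(x,\gamma)|^2\,d\mu(z)\ll(LY)^\eps HL^6Y\big(L^2+gL^4Y^{\theta-\frac12}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $X\ge3$ let $K_X(z,z')$ be the indicator function of $\rho(z,z')\le\log X$, and let $*$ denote composition of kernels. A ball of radius $r$ has area $2\pi(\cosh r-1)$. We need three standard facts.
\begin{itemize}
\item[(a)] We have $K_{3X_1}*K_{3X_2}(z,z')\gg1$ when $X_1,X_2\ge1$ and $\rho(z,z')\le\log(X_1X_2)$. Indeed, both balls contain the unit ball about a suitable point on the segment from $z$ to $z'$.
\item[(b)] We have $K_X*K_X(i,\gamma i)\ll X/\|\gamma\|$, and it vanishes for $\|\gamma\|>2X$. Here $\|\gamma\|^2=2\cosh\rho(i,\gamma i)$ is the sum of the squares of the entries. Indeed, if $z_0$ is the midpoint of $i$ and $\gamma i$, then
\[
\cosh\rho(z,i)+\cosh\rho(z,\gamma i)=2\cosh\big(\tfrac12\rho(i,\gamma i)\big)\cosh\rho(z,z_0),
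\]
so $\cosh\rho(z,z_0)\le2X/\|\gamma\|$ on the intersection of the two balls.
\item[(c)] For a congruence subgroup $\Gamma'$, the operator with kernel $K_X$ has norm $O(X^{1/2+\theta}\log X)$ on the functions of mean zero in $L^2(\Gamma'\backslash\HH)$. Indeed, at the spectral value $\frac14-s^2$ it acts as multiplication by $\int K_X(i,z)y^{1/2+s}d\mu(z)$, see~\cite[Chapters 1 and 7]{Iw}. Here $|\operatorname{Re}s|\le\theta$, and the domain of integration lies in $1/X\le y\le X$, $|x|\ll(Xy)^{1/2}$.
\end{itemize}
Put $K:=K_{3Y}*K_{3L^6}$. By (a), the left-hand side of~\eqref{keyb} is $O(\sum_{t,t'\in\T_g}|I(t,t')|)$, where
\[
I(t,t'):=\int_{\mathcal S}\sum_{\gamma\in\Gamma}K(z,\gamma i)f(x,\gamma)\,d\mu(z),\qquad f(x,\gamma):=\Psi_t(x,\gamma v_t)\overline{\Psi_{t'}(x,\gamma v_{t'})}
\]
and $t'=(\ell_1',\ell_2',d')$.

Let $q_t:=|d|g\ell_1\ell_2$. Let $\Omega_t$ be the set of primitive vectors modulo $q_t$, taken up to multiplication by those units which are squares modulo $\ell_1$ and $\ell_2$. As $-1$ is such a unit, $\Gamma$ acts on $\Omega_t$. The value $\Psi_t(x,v)$ depends only on the class of $v$ in $\Omega_t$. We shall use the following observation repeatedly.
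\begin{itemize}
\item[(d)] Fix $x$, the class of $v$ modulo $q_t/\ell_1$, and a non-zero class of $k$ modulo $\ell_1$. As $u$ varies modulo $\ell_1$, the argument of $\Phi_{\ell_1}$ (when defined) runs over a coset of $\ell_1^{-1}\Z/\Z$, and the other factors of $\Psi_t$ do not change. The same holds for $\ell_2$.
\end{itemize}
Let $\Gamma_t$ be the stabilizer of the class of $v_t$ in $\Omega_t$. Then $\Gamma':=\Gamma_t\cap\Gamma_{t'}$ is a congruence subgroup, and $f(x,\gamma)$ depends only on $\gamma\Gamma'$. Hence
\[
I(t,t')=\sum_{\sigma\in\Gamma/\Gamma'}\int_{\mathcal S}f(x,\sigma)V(\sigma^{-1}z)\,d\mu(z),\qquad V(z):=\sum_{\gamma\in\Gamma'}K(z,\gamma i).
\]
We write $V$ as the sum of its mean value on $\Gamma'\backslash\HH$ and a function $V_0$ of mean zero.

\medskip
\noindent\textbf{The mean value.} It is $O(L^6Y/[\Gamma:\Gamma'])$, and $\mathcal S$ has area $H/2$. Its contribution to $I(t,t')$ is therefore $O(HL^6Y\lambda(t,t'))$, where $\lambda(t,t')$ is the supremum over $x$ of the absolute value of the average of $f(x,\sigma)$ over $\sigma\in\mathrm{SL}_2(\Z/[q_t,q_{t'}]\Z)$. In this average the components of $\sigma$ at distinct primes are independent. By (d) and the vanishing condition for balanced polynomials, $\lambda(t,t')=0$ unless $\ell_1\ell_2\mid q_{t'}$ and $\ell_1'\ell_2'\mid q_t$. Two cases remain.

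Suppose first that $\{\ell_1,\ell_2\}=\{\ell_1',\ell_2'\}$. Call $\sigma$ \emph{admissible} if the second entries of $\sigma v_t$ and $\sigma v_{t'}$ are divisible by $d$ and $d'$ respectively. Only admissible $\sigma$ contribute, and their proportion is at most $1/[d,d']$. By (d) and the Cauchy--Schwarz inequality, the average of $|f|$ over the components at $\ell_1$ and $\ell_2$ is at most $1$. So $\lambda(t,t')\le1/[d,d']$, and the sum over these pairs is $O(L^{2+\eps})$.

Otherwise, every prime occurring in only one of the two pairs $\{\ell_1,\ell_2\}$, $\{\ell_1',\ell_2'\}$ divides the third entry of the other triple. Since $|d|,|d'|\le8L\le L^2$, there are then just three distinct primes, and each of $d,d'$ is a multiple of one of them. There are $O(L^3)$ such pairs $(t,t')$. By (d), the average of $|\Psi_t(x,\sigma v_t)|^2$ is at most $1/|d|$, so each of them has $\lambda(t,t')\le|dd'|^{-1/2}\le1/L$.

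Altogether the mean values contribute $O(HL^6Y\cdot L^{2+\eps})$, which is the first term of~\eqref{keyb}.

\medskip
\noindent\textbf{The function $V_0$.} At most $g\prod_{p\mid g}(1+1/p)$ points $(u:k)$ of $\mathbb P^1(\Z/dg\Z)$ have $d\mid k$. Together with (d), this gives $\sum_{v\in\Omega_t}|\Psi_t(x,v)|^2\ll gL^{2+\eps}$. As $\Gamma/\Gamma'$ embeds in $\Omega_t\times\Omega_{t'}$, we deduce
\begin{equation}\label{A1}
\sum_{\sigma\in\Gamma/\Gamma'}\int_{\mathcal S}|f(x,\sigma)|^2\,d\mu(z)\ll Hg^2L^{4+\eps}.
\end{equation}
For any $t,t'$, define admissibility as above; again only admissible $\sigma$ contribute. We have
\[
\sum_{\substack{\sigma\in\Gamma/\Gamma'\\\text{admissible}}}\int_{\mathcal S}|V_0(\sigma^{-1}z)|^2\,d\mu(z)=\int_{\Gamma'\backslash\HH}|V_0(z)|^2\,\#\{\gamma\in\Gamma\text{ admissible}:\gamma z\in\mathcal S\}\,d\mu(z).
\]
A matrix counted on the right is determined by its bottom row $(h_1,h_2)$. This is a primitive vector which lies in a fixed sublattice of $\Z^2$ of index at least $[d,d']$, and also in the ellipse $|h_1z+h_2|^2\le Hy$, of area $\pi H$. If the points of the sublattice in the ellipse are collinear, at most two of them are primitive. If not, their number is $O(H/[d,d'])$. So the last display is
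\begin{equation}\label{A2}
\ll\Big(1+\frac H{[d,d']}\Big)\|V_0\|^2.
\end{equation}
Moreover, $V$ is obtained by applying $K_{3Y}$ to $V_1(z):=\sum_{\gamma\in\Gamma'}K_{3L^6}(z,\gamma i)$. By (c) and (b),
\begin{equation}\label{A3}
\|V_0\|^2\ll Y^{1+2\theta+\eps}\|V_1\|^2,\qquad\|V_1\|^2=\sum_{\gamma\in\Gamma'}K_{3L^6}*K_{3L^6}(i,\gamma i)\ll\sum_{\substack{\gamma\in\Gamma_t\cap\Gamma_{t'}\\\|\gamma\|\le6L^6}}\frac{L^6}{\|\gamma\|}.
\end{equation}

It remains to sum over $t$ and $t'$. Since $H\ge L^2/g^2$, we have
\begin{equation}\label{A4}
\sum_{t,t'\in\T_g}\Big(1+\frac H{[d,d']}\Big)\ll HL^{4+\eps}.
\end{equation}
Let $r(\gamma)$ be the number of $t\in\T_g$ with $\gamma\in\Gamma_t$. If $\gamma=\big(\begin{smallmatrix}a_1&b\\c&a_2\end{smallmatrix}\big)\in\Gamma_t$, then $d\ell_1\ell_2$ divides
\[
\det(v_t,\gamma v_t)=c\ell_2^2+(a_1-a_2)\ell_1\ell_2-b\ell_1^2,
\]
and in particular $\ell_1\mid c$ and $\ell_2\mid b$. If the trace of $\gamma$ is not $\pm2$, then $\gamma$ has no rational eigenvector, so $b$, $c$ and this determinant are all non-zero. For $\|\gamma\|\le6L^6$ the divisor bound then gives $r(\gamma)\ll L^\eps$. If the trace is $\pm2$ we use the trivial bound $r(\gamma)\ll L^3$. There are $O(T^{2+\eps})$ matrices with $\|\gamma\|\le T$, and $O(T^{1+\eps})$ of them have trace $\pm2$. Consequently
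\begin{equation}\label{A5}
\sum_{t,t'\in\T_g}\|V_1\|^2\ll L^6\sum_{\|\gamma\|\le6L^6}\frac{r(\gamma)^2}{\|\gamma\|}\ll L^{12+\eps}.
\end{equation}
We apply the Cauchy--Schwarz inequality first over $\sigma$ and $z$, and then over $t$ and $t'$. By~\eqref{A1}--\eqref{A5}, the total contribution of the functions $V_0$ is
\[
\ll(LY)^\eps(Hg^2L^4)^{\frac12}(HL^4)^{\frac12}\,Y^{\frac12+\theta}L^6=(LY)^\eps HL^6Y\cdot gL^4Y^{\theta-\frac12}.
\]
This is the second term of~\eqref{keyb}.
\end{proof}

\end{document}
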